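\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\mathbf{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hull}{\operatorname{Hull}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Fourier dimension of sphere packings]{Fourier dimension of Soddy sphere packings and higher-dimensional limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
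We prove that the residual set of every integral Soddy sphere packing has Fourier dimension exactly two, which is strictly less than its Hausdorff dimension. For each $n\geq5$ with $n\equiv1\pmod4$, we also construct a geometrically finite Kleinian group whose limit set in $\R^n$ has Fourier dimension exactly $n-1$ and Hausdorff dimension greater than $n-1$. This answers negatively, in each of these dimensions, the question of whether nondegenerate limit sets are Salem sets. The obstruction to Fourier decay is a modular form of singular weight, whose real part stays positive on the convex hull of the limit set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A classical theme in harmonic analysis is that the size of a set limits the rate at which the Fourier transform of a measure on it can decay. The \emph{Fourier dimension} $\dim_FK$ of a Borel set $K\subset\R^n$ is the supremum of those $\alpha\in[0,n]$ for which some probability measure $\mu$ on $K$ satisfies
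$$\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x)=O(|\xi|^{-\alpha/2}).$$
It never exceeds the Hausdorff dimension $\dim_HK$ (see \cite{Mattila}), and $K$ is called a \emph{Salem set} when the two agree. Round spheres have this property because they are curved. Fractal examples were obtained by Salem \cite{Salem} through a random construction, and by Kaufman \cite{Kaufman2} through Diophantine approximation. At the other extreme, the middle third Cantor set has Fourier dimension zero.

For a set generated by a dynamical system, nonlinearity plays the part of curvature. Kaufman \cite{Kaufman1} showed this for sets defined by continued fractions. Bourgain and Dyatlov \cite{BD} proved that the limit set of a nonelementary convex cocompact Fuchsian group has positive Fourier dimension, and applied this to the scattering resonances of hyperbolic surfaces. Positivity of the Fourier dimension was extended to Zariski dense Schottky groups in the plane by Li, Naud and Pan \cite{LNP}, and to Zariski dense convex cocompact groups in all dimensions by Baker, Khalil and Sahlsten \cite{BKS}. Recently Lequen and Sahlsten \cite{LS} have given an explicit lower bound for Fuchsian limit sets of dimension greater than $\frac12$.

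These lower bounds are far below the Hausdorff dimension, although numerical experiments suggest that nonlinear self-conformal measures can come close to the optimal decay \cite[fig 1]{Sahlsten}. In the opposite direction, Fraser \cite[thm 5.5]{Fraser} has used parabolic points to show that the Patterson--Sullivan measure of a geometrically finite group can fail to decay optimally. His result concerns one particular measure, and leaves room for a better one on the same set. One is thus left with the following
\begin{prob}\label{prob:salem}
Let $K\subset\R^n$ be the limit set of a geometrically finite Kleinian group, and suppose that $K$ lies in no sphere or hyperplane. What is the Fourier dimension of $K$? In particular, must $K$ be a Salem set?
\end{prob}

The best known limit set in $\R^3$ comes from the packings described by Soddy \cite{Soddy}. One begins with five mutually tangent spheres, and repeatedly adds the second sphere tangent to four mutually tangent ones. The \emph{residual set} of the packing is what remains of $\R^3$ when the open balls are removed. Its Hausdorff dimension has been estimated numerically as $2.4739\ldots$ \cite{BDP}. A packing is \emph{integral} if all of its curvatures are integers, as in Soddy's ``bowl of integers'', which starts from the curvatures $-1,2,2,3,3$. In this article we solve problem \ref{prob:salem} for these sets. Our main result is
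\begin{thm}\label{thm:main}
Let $K$ be the residual set of an integral Soddy packing. Then
$$\dim_FK=2<\dim_HK.$$
More precisely, there is a constant $c>0$ such that every probability measure $\mu$ on $K$ satisfies $\limsup_{|\xi|\to\infty}|\xi|\,|\widehat\mu(\xi)|\geq c$.
\end{thm}
Thus no measure on the whole fractal has a better rate of decay than the surface measure on a single one of its spheres. The same phenomenon occurs in arbitrarily high dimension:
\begin{thm}\label{thm:high}
For each $n\geq5$ with $n\equiv1\pmod4$, there is a geometrically finite Kleinian group whose limit set $K$ is a compact subset of $\R^n$, lies in no sphere or hyperplane, and satisfies
$$\dim_FK=n-1<\dim_HK.$$
\end{thm}

To control all measures on $K$ at once, we construct trigonometric series that are large and positive on $K$ but have few frequencies. Testing measures against such series is a standard device, familiar from the theory of van der Corput sets \cite{KMF}. Our series are restrictions of known modular forms of singular weight. For theorem \ref{thm:main} we use a Hermitian theta series over the Eisenstein integers, of the type studied in \cite{DK}. For theorem \ref{thm:high} we use the additive lift of a Jacobi theta series, a construction due to Maass and Gritsenko (see \cite{EZ,Gritsenko,Borcherds}). The idea of following a theta series along a geodesic by repeated inversion goes back to Hardy and Littlewood \cite{HL}. The point established here is that the real parts of these forms keep one sign on the entire convex hull of $K$.

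The article is organized as follows. Section \ref{sec:background} collects what we need from hyperbolic geometry, and gives a criterion for bounding the Fourier dimension. In section \ref{sec:theta} we construct the theta series attached to the Soddy packing and prove its positivity. Theorem \ref{thm:main} is deduced in section \ref{sec:main}, together with a consequence for packings that are not integral. Section \ref{sec:high} contains the proof of theorem \ref{thm:high}.

\section{Background}\label{sec:background}
We write $\e(y)=e^{2\pi iy}$. The Fourier dimension is monotone under inclusion and invariant under similarities. The surface measure on a round sphere in $\R^n$ has Fourier transform $O(|\xi|^{-(n-1)/2})$ \cite{Mattila}, so any set containing a round sphere has Fourier dimension at least $n-1$. When we speak of measures on a subset of $\R^n\cup\{\infty\}$, the point $\infty$ is discarded.

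Let $\HH^{n+1}=\{P=(x,t):x\in\R^n,\ t>0\}$ be hyperbolic space. We split the boundary coordinate as $x=(z,\zeta)\in\R\times\R^{n-1}$. M\"obius transformations of $\R^n\cup\{\infty\}$ are identified with isometries of $\HH^{n+1}$, and
$$\iota(P)=P/|P|^2$$
denotes inversion in the unit sphere. The function $\log t$ is $1$-Lipschitz. The distance from $P$ to the hyperplane $z=0$ is $\arsinh(|z|/t)$, and its distance to the vertical geodesic over $x'$ is $\arsinh(|x-x'|/t)$. For a closed set $K\subset\R^n\cup\{\infty\}$ we write $\hull(K)$ for its hyperbolic convex hull. This contains each geodesic with both ends in $K$, and is disjoint from the open half-space over any open ball that misses $K$.

Isometries act linearly, by composition, on the space of functions
\begin{equation}\label{eq:linear}
P\longmapsto\frac{a-2\lambda\cdot\zeta-2uz+b|P|^2}{t},\qquad a,b,u\in\R,\ \lambda\in\R^{n-1},
\end{equation}
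and preserve the quadratic form $|\lambda|^2+u^2-ab$. This is the usual Lorentzian model. If $L\subset\R^{n-1}$ is a lattice with $|\lambda|^2\in\Z$ for all $\lambda\in L$, we let $\G_L$ be the group of isometries preserving the lattice $a,b,u\in\Z$, $\lambda\in L$. It is discrete, and it contains $\iota$, the reflection $z\mapsto-z$, and the translations by $\Z\times L$.

Our lower bounds for Hausdorff dimension come from
\begin{lem}\label{lem:gap}
Let $n\geq2$, and let $\G$ be a discrete group of isometries of $\HH^{n+1}$ with limit set $K$. Suppose that a subgroup $\G_0$ preserves a hyperplane and acts on it with finite covolume, and that $K$ is not equal to the boundary of this hyperplane. Then $\dim_HK>n-1$.
\end{lem}
\begin{proof}
The group $\G_0$ has critical exponent $n-1$, and its Poincar\'e series diverges there. By \cite[prop 2]{DOP}, a subgroup of divergence type with a strictly smaller limit set has a strictly smaller critical exponent. Finally, the critical exponent of a nonelementary discrete group is the Hausdorff dimension of its conical limit set \cite{BJ,Paulin}.
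\end{proof}

Put $k=\frac{n-1}{2}>0$. By a \emph{singular series of excess} $\eta\geq0$ we mean a function
\begin{equation}\label{eq:singular}
F(x,t)=t^k\sum_jc_j\,e^{-2\pi|\xi_j|t}\,\e(\xi_j\cdot x),\qquad\text{where}\quad\sum_{|\xi_j|\leq R}|c_j|=O(R^{2k+\eta})
\end{equation}
for $R\geq1$. Here $c_j\in\C$, and the frequencies $\xi_j\in\R^n$ need not be distinct. Our upper bounds for Fourier dimension come from
\begin{lem}\label{lem:criterion}
Let $K\subset\R^n\cup\{\infty\}$ be closed, with at least two finite points. Suppose that $F$ is a singular series of excess $\eta$, and that for some $c,\delta>0$ we have $\re F\geq c$ at all points within distance $\delta$ of $\hull(K)$. Then there is a $c'>0$ such that
$$\limsup_{|\xi|\to\infty}|\xi|^{k+\eta}|\widehat\mu(\xi)|\geq c'$$
for every probability measure $\mu$ on $K$. In particular $\dim_FK\leq n-1+2\eta$.
\end{lem}
\begin{proof}
There is an $r>0$ such that each finite $x\in K$ has a finite $x'\in K$ with $|x-x'|\geq r$. The isometry $P\mapsto\iota(P-x)$ sends $(x,t)$ to $(0,1/t)$, and sends the geodesic from $x$ to $x'$ to the vertical line over a point of norm at most $1/r$. Hence $(x,t)$ is within distance $\arsinh(t/r)$ of $\hull(K)$. For $t\leq r\sinh\delta$ we may therefore integrate the inequality $\re F(x,t)\geq c$ against $\mu$, which gives
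\begin{equation}\label{eq:test}
c\leq t^k\sum_j|c_j|\,e^{-2\pi|\xi_j|t}\,|\widehat\mu(\xi_j)|.
\end{equation}
Suppose that $|\widehat\mu(\xi)|\leq B|\xi|^{-k-\eta}$ for $|\xi|>R_0$, where $R_0\geq1$ is a power of two. The frequencies with $|\xi_j|\leq R_0$ contribute to \eqref{eq:test} an amount that tends to zero with $t$. For each power of two $R\geq R_0$, those with $R<|\xi_j|\leq2R$ contribute at most
$$CB(Rt)^ke^{-2\pi Rt},$$
where $C$ depends only on $F$. The sum of $(Rt)^ke^{-2\pi Rt}$ over all powers of two is bounded independently of $t$. Letting $t\to0$, we find that $B$ is at least a positive constant depending only on $F$ and $c$.
\end{proof}

\section{Theta series for the Soddy packing}\label{sec:theta}
In this section $n=3$ and $k=1$. We build a singular series that is positive near the convex hull of one standard Soddy packing. This is the heart of the proof of theorem \ref{thm:main}.

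We first recall the structure of these packings; see \cite{Boyd,Kontorovich}. Given five mutually tangent spheres, each four of them have a common orthogonal sphere. The packing is the orbit of the original five under the group generated by the inversions in these five dual spheres. It is also preserved by each M\"obius transformation that permutes the original five. Any two Soddy packings are M\"obius equivalent.

Regard $\zeta$ as a complex number, and set
$$\omega=e^{\pi i/3},\qquad\OO=\Z[\omega],\qquad\OO^*=\frac{1}{\sqrt{-3}}\OO.$$
The \emph{standard packing} is generated by the planes $z=0$ and $z=1$ and the three spheres of radius $\frac12$ with centers $(\frac12,0)$, $(\frac12,1)$, $(\frac12,\omega)$. Let $K_0$ be its residual set, including the point $\infty$. Both $K_0\setminus\{\infty\}$ and $\hull(K_0)$ lie in the slab $0\leq z\leq1$.

Let $G\leq\G_\OO$ be generated by $\iota$, the reflection $\sigma:z\mapsto1-z$, and the translations of $\zeta$ by $\OO$. Then $G$ preserves $K_0$. Indeed, $\sigma$ exchanges the two planes and fixes the three spheres. The inversion $\iota$ exchanges the plane $z=1$ with the first sphere, and fixes the other three members of the configuration. Finally, three of the dual spheres are the vertical planes over the sides of the triangle with vertices $0,1,\omega$. The reflections in these, together with the symmetries of the triangle, generate a group containing all translations by $\OO$.

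\begin{lem}\label{lem:reduce}
Each point of $\hull(K_0)$ is $G$-equivalent to a point with $t\geq0.64$.
\end{lem}
\begin{proof}
Using $\sigma$ and a translation, we may arrange that $0\leq z\leq\frac12$ and $|\zeta|^2\leq\frac13$, without changing $t$. If $t<0.64$, then
$$|P|^2<\tfrac14+\tfrac13+0.64^2<0.993,$$
so $\iota$ multiplies $t$ by more than $1/0.993$. The new point again lies in $\hull(K_0)$, and we may repeat the process until $t\geq0.64$.
\end{proof}

Give $\C^2=\R^4$ its standard real inner product $\langle\ ,\ \rangle$. For $v=(\alpha,\beta)\in\C^2$ let
$$\xi(v)=(|\alpha|^2-|\beta|^2,\ 2\alpha\bar\beta)\in\R\times\C$$
be the Hopf map, so that $|\xi(v)|=|v|^2$ and
$$x\cdot\xi(v)=z(|\alpha|^2-|\beta|^2)+2\re(\bar\alpha\beta\zeta).$$
With $\Lambda=\OO^*\oplus\OO$, define
\begin{equation}\label{eq:U}
g_P(v)=t\,e^{-2\pi t|v|^2}\e(x\cdot\xi(v)),\qquad U(P)=\sum_{v\in\Lambda}g_P(v).
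\end{equation}
A translate of $\Lambda$ has $O(R^2)$ points with $|v|^2\leq R$. Hence the sum of $g_P$ over any translate of $\Lambda$ is a singular series of excess zero.

\begin{lem}\label{lem:poisson}
Let $J(\alpha,\beta)=(\bar\beta,-\bar\alpha)$. For each $v_0\in\C^2$ we have
$$\sum_{v\in\Lambda}\e(2\langle v,v_0\rangle)\,g_P(v)=\sum_{v\in\Lambda-Jv_0}g_{\iota P}(v).$$
In particular $U(\iota P)=U(P)$.
\end{lem}
\begin{proof}
Write $x\cdot\xi(v)=\langle v,Hv\rangle$ with $H$ a real symmetric $4\times4$ matrix. Its eigenvalues are $\pm|x|$, each occurring twice, so that
$$-(H+it)^{-1}=\frac{-H+it}{|P|^2}.$$
For $\operatorname{Im}\kappa>0$ one has $\int_\R\e(\kappa y^2-2yy')\,dy=(-2i\kappa)^{-1/2}\e(-y'^2/\kappa)$. Applying this along the eigenvectors of $H$, with $\kappa=\pm|x|+it$, gives
$$\int_{\R^4}g_P(v)\,\e(-2\langle v,v'\rangle)\,dv=\tfrac14\,g_{(-x,t)/|P|^2}(v')=\tfrac14\,g_{\iota P}(Jv').$$
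The last step holds because $|Jv|=|v|$ and $\xi(Jv)=-\xi(v)$. The lattice $\Lambda$ has covolume $\frac{\sqrt3}{6}\cdot\frac{\sqrt3}{2}=\frac14$. Its dual for the pairing $2\langle\ ,\ \rangle$ is $\OO\oplus\OO^*$, which $J$ maps onto $\Lambda$. The lemma now follows from Poisson summation.
\end{proof}

The function $U$ is not invariant under $\sigma$, but a suitable real part of it is. We set
\begin{equation}\label{eq:Theta}
\Theta=2\re\left(e^{-\pi i/3}U\right).
\end{equation}
\begin{lem}\label{lem:invariant}
The function $\Theta$ is invariant under $G$.
\end{lem}
\begin{proof}
Invariance under $\iota$ follows from lemma \ref{lem:poisson}. If $(\alpha,\beta)\in\Lambda$ and $\lambda\in\OO$, then $\bar\alpha\beta\lambda\in\OO^*$, so $2\re(\bar\alpha\beta\lambda)\in\Z$. This gives invariance under the translations.

To treat $\sigma$, write $U=U_0+U_1$, where $U_0$ consists of the terms with $\alpha\in\OO$. Complex conjugation of either $U_j$ has the effect of replacing $x$ by $-x$. The substitution $v\mapsto Jv$ preserves $\OO\oplus\OO$, so $U_0$ is real and
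\begin{equation}\label{eq:split}
\Theta=U_0+2\re\left(e^{-\pi i/3}U_1\right).
\end{equation}
The substitution $\beta\mapsto-\beta$ shows that each $U_j$ is even in $\zeta$, and therefore
$$U_j(-z,\zeta,t)=\overline{U_j(z,\zeta,t)}.$$
Now $|\alpha|^2\in\frac13+\Z$ for all $\alpha\in\OO^*\setminus\OO$, so the translation $z\mapsto z+1$ multiplies $U_j$ by $\e(j/3)$. It follows that $U_0\circ\sigma=U_0$, and that
$$e^{-\pi i/3}\,U_1\circ\sigma=e^{\pi i/3}\,\overline{U_1}=\overline{e^{-\pi i/3}U_1}.$$
Thus both terms of \eqref{eq:split} are invariant.
\end{proof}

We come now to the key estimate.
\begin{prop}\label{prop:positive}
At each point within distance $\frac1{20}$ of $\hull(K_0)$ we have $\Theta\geq\frac25$.
\end{prop}
\begin{proof}
By lemmas \ref{lem:reduce} and \ref{lem:invariant}, we may assume that our point $P=(z,\zeta,t)$ is within distance $\frac1{20}$ of a point of the slab $0\leq z\leq1$ of height at least $0.64$. Then
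\begin{equation}\label{eq:region}
t\geq0.64\,e^{-1/20}>0.6,\qquad-t\sinh\tfrac1{20}\leq z\leq1+t\sinh\tfrac1{20}.
\end{equation}
Put $q=e^{-2\pi t}$, so that $q<0.0231$. The ring $\OO$ has at most $6m$ elements of norm $m\geq1$. Using this to bound the tails, we find
\begin{align*}
\sum_{\alpha\in\OO}q^{|\alpha|^2}&=1+6q+6q^3+\cdots<1.14,\\
\sum_{\alpha\in\OO^*\setminus\OO}q^{|\alpha|^2}&=6q^{1/3}(1+q+2q^2+\cdots)<1.025\cdot6q^{1/3}.
\end{align*}
Separating the term $v=0$ of $U_0$ gives $U_0/t\geq2-1.14^2>0.7$. Separating the six terms of $U_1$ with $|\alpha|^2=\frac13$ and $\beta=0$ gives
$$\left|U_1/t-6q^{1/3}\e(z/3)\right|\leq6q^{1/3}(1.025\cdot1.14-1)<0.17\cdot6q^{1/3}.$$
By \eqref{eq:split}, therefore,
\begin{equation}\label{eq:lower}
\frac{\Theta(P)}{t}\geq0.7+12q^{1/3}\left(\cos\frac{\pi(2z-1)}{3}-0.17\right).
\end{equation}

If $t\leq2$, then \eqref{eq:region} gives $-\frac18\leq z\leq\frac98$. The cosine in \eqref{eq:lower} is then at least $\cos\frac{5\pi}{12}>0.25$, so $\Theta(P)\geq0.7t>\frac25$. If $t>2$, then $q^{1/3}<0.0152$, so the right side of \eqref{eq:lower} exceeds $0.7-12\cdot0.0152\cdot1.17>0.48$. Again $\Theta(P)>\frac25$.
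\end{proof}

\section{Proof of main theorem}\label{sec:main}
Lemma \ref{lem:criterion} and proposition \ref{prop:positive} already determine the Fourier dimension of $K_0$. An inversion does not respect the Fourier transform, however, so a further argument is needed for other packings. This is where integrality enters.

For $x_0\in\R^3$ let $K(x_0)=\iota(K_0-x_0)$. A M\"obius transformation that sends $x_0$ to $\infty$ is the composite of $x\mapsto\iota(x-x_0)$ with a similarity. Hence the residual set of any Soddy packing is similar to $K_0$ or to some $K(x_0)$. We call $x_0$ \emph{rational} if it lies in $\Q\times\Q(\omega)$.

\begin{lem}\label{lem:rational}
If the packing with residual set $K(x_0)$ is similar to an integral packing, then $x_0$ is rational.
\end{lem}
\begin{proof}
Let $x_0=(z_0,\zeta_0)$. Up to sign, the images of the five original spheres have curvatures
$$2z_0,\qquad2(1-z_0),\qquad2(z_0^2-z_0+|\zeta_0-\lambda|^2)\quad(\lambda=0,1,\omega).$$
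By hypothesis, these numbers are integer multiples of a single real number. The sum of the first two is $2$, so all five are rational. Hence $z_0\in\Q$. Taking differences of the last three shows that $\re\zeta_0$ and $\re(\bar\omega\zeta_0)$ are rational, so $\zeta_0\in\Q(\omega)$.
\end{proof}

\begin{prop}\label{prop:cusp}
If $x_0$ is rational, then $P\mapsto U(x_0+\iota P)$ is a singular series of excess zero.
\end{prop}
\begin{proof}
The quadratic form $v\mapsto x_0\cdot\xi(v)$ takes rational values on $\Lambda$. Hence $\e(x_0\cdot\xi(v))$ is periodic modulo a sublattice of finite index, and is a finite linear combination of characters $\e(2\langle v,v_0\rangle)$ of $\Lambda$. Since
$$U(x_0+\iota P)=\sum_{v\in\Lambda}\e(x_0\cdot\xi(v))\,g_{\iota P}(v),$$
lemma \ref{lem:poisson} expresses this function as a finite linear combination of sums of $g_P$ over translates of $\Lambda$.
\end{proof}

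We can now prove theorem \ref{thm:main}. Its statement is unaffected by similarities, so by lemma \ref{lem:rational} we may assume that $K=K_0$, or that $K=K(x_0)$ with $x_0$ rational. Accordingly, put
$$F(P)=2e^{-\pi i/3}U(P)\qquad\text{or}\qquad F(P)=2e^{-\pi i/3}U(x_0+\iota P).$$
By proposition \ref{prop:cusp}, this is a singular series of excess zero. The isometry $P\mapsto x_0+\iota P$ carries $\hull(K(x_0))$ onto $\hull(K_0)$. In either case, then, proposition \ref{prop:positive} shows that $\re F\geq\frac25$ within distance $\frac1{20}$ of $\hull(K)$. Lemma \ref{lem:criterion} gives the asserted lower bound for $\limsup|\xi||\widehat\mu(\xi)|$, and with it $\dim_FK\leq2$. Equality holds because $K$ contains round spheres.

It remains to bound the Hausdorff dimension, which is a M\"obius invariant. The argument of lemma \ref{lem:reduce} shows that the subgroup of $G$ generated by $\iota$ and the translations moves each point of the hyperplane $z=0$ into the region $|\zeta|^2\leq\frac13$, $t\geq0.64$. So this subgroup acts on the hyperplane with finite covolume. The limit set of $G$ therefore contains the plane $z=0$, and also its image $z=1$ under $\sigma$. This limit set lies in the closed invariant set $K_0$, so lemma \ref{lem:gap} gives $\dim_HK=\dim_HK_0>2$. This proves theorem \ref{thm:main}.\qed

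\medskip
The value of the Fourier dimension persists for packings that are generic in the sense of Baire.
\begin{cor}
The set of $x_0\in\R^3$ with $\dim_FK(x_0)=2$ contains a dense $G_\delta$.
\end{cor}
\begin{proof}
Since $\dim_FK_0<3$, the set $K_0$ has no interior, so $\Omega=\R^3\setminus K_0$ is open and dense. For $x_0\in\Omega$ and a probability measure $\nu$ on the compact set $K_0$ (now allowing mass at $\infty$), let $\nu_{x_0}$ be its image under $x\mapsto\iota(x-x_0)$. Each probability measure on $K(x_0)$ arises in this way.

For $j\geq1$, let $\Omega_j$ consist of those $x_0\in\Omega$ such that for every $\nu$ there is a $\xi$ with
$$|\xi|>j,\qquad|\widehat{\nu_{x_0}}(\xi)|>|\xi|^{-1-1/j}.$$
For fixed $\xi$, the number $\widehat{\nu_{x_0}}(\xi)$ is jointly continuous in $x_0$ and $\nu$, and the space of measures $\nu$ is weakly compact. Hence $\Omega_j$ is open. By the proof of theorem \ref{thm:main} it contains all rational points of $\Omega$, so it is dense. If $x_0$ lies in every $\Omega_j$, then no probability measure on $K(x_0)$ has Fourier transform $O(|\xi|^{-\beta})$ with $\beta>1$. Since $K(x_0)$ contains spheres, $\dim_FK(x_0)=2$.
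\end{proof}
We do not know whether the same value holds for every Soddy packing.

\section{Higher-dimensional limit sets}\label{sec:high}
In this last section we prove theorem \ref{thm:high}. Thus $n=2k+1$ with $k\geq2$ even. Put
$$N=1,\ L=E_8^{k/4}\quad\text{if }4\mid k,\qquad\quad N=2,\ L=D_4\oplus E_8^{(k-2)/4}\quad\text{otherwise},$$
with the lattice $L\subset\R^{2k}$ scaled so that its roots have length one. Then $|\lambda|^2\in\Z$ on $L$, and $N|\lambda|^2\in\Z$ on the dual lattice
$$L^*=\{\lambda:2\lambda\cdot L\subset\Z\},$$
which contains $L$ with index $N^2$.

For $\ell=(a,b,\lambda)\in\Z^2\times L$, define functions of the form \eqref{eq:linear} by
$$h_\ell(P)=\frac{a-2\lambda\cdot\zeta+b|P|^2}{t},\qquad s(P)=\frac zt.$$
Let $G_0\leq\G_L$ be the group of isometries that fix $s$ and permute the $h_\ell$. It has index two in the integral orthogonal group of the form $|\lambda|^2-ab$. It is therefore finitely generated, and acts on the hyperplane $z=0$ with finite covolume \cite{BHC}. It contains $\iota$ and the translations by $L$, and it preserves the cone
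$$\mathcal C=\{\ell\neq0:\ a,b\geq0,\ ab=|\lambda|^2\}.$$
For $\ell\in\mathcal C$ we have $h_\ell>0$. Indeed $h_\ell=a/t$ if $b=0$, and otherwise
\begin{equation}\label{eq:hl}
t\,h_\ell(P)=b\left(z^2+|\zeta-\lambda/b|^2+t^2\right).
\end{equation}

\begin{lem}\label{lem:count}
The number of primitive $\ell\in\mathcal C$ with $h_\ell(P)\leq R$ is $O((1+R)^n)$, uniformly in $P$.
\end{lem}
\begin{proof}
For distinct primitive $\ell,\ell'\in\mathcal C$, the invariant pairing $ab'+a'b-2\lambda\cdot\lambda'$ is a positive integer. Move $P$ to $(0,0,1)$ by an isometry, and let $(a,b,\lambda,u)$ now denote the real coordinates \eqref{eq:linear} of the transformed function $h_\ell$. Then $h_\ell(P)=a+b$, and $y_\ell=(a-b,2\lambda,2u)/(a+b)$ is a unit vector in $\R^{n+1}$. In these terms the pairing equals
$$\tfrac14\,h_\ell(P)\,h_{\ell'}(P)\,|y_\ell-y_{\ell'}|^2.$$
So the unit vectors $y_\ell$ with $h_\ell(P)\leq R$ are separated by at least $2/R$.
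\end{proof}

For $m\geq1$ put $c(m)=\sum d^{k-1}$, summed over the divisors $d$ of $m$ that are prime to $N$. Set $c(m\ell)=c(m)$ for primitive $\ell\in\mathcal C$. Let
$$\mathcal G_k(\tau)=-\frac{B_k}{2k}+\sum_{m\geq1}\sigma_{k-1}(m)\e(m\tau)$$
be the usual Eisenstein series, with $B_k$ the Bernoulli number. Define
$$E(\tau)=c_0+\sum_{m\geq1}c(m)\e(m\tau)=\begin{cases}\mathcal G_k(\tau),&N=1,\\ \mathcal G_k(\tau)-2^{k-1}\mathcal G_k(2\tau),&N=2.\end{cases}$$
The transformation law of $\mathcal G_k$, whose extra term for $k=2$ cancels here, gives
\begin{equation}\label{eq:Estar}
E^*(\tau):=(i/\tau)^kE(-1/\tau)=\begin{cases}\mathcal G_k(\tau),&N=1,\\ \frac12\mathcal G_k(\tau/2)-\mathcal G_k(\tau),&N=2.\end{cases}
\end{equation}
Now $B_k$ is negative if $4\mid k$ and positive otherwise. Hence both $c_0$ and the constant term $c_0^*$ of $E^*$ are positive.

Our replacement for the theta series \eqref{eq:U} is
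\begin{equation}\label{eq:Psi}
\Psi(P)=w^k\Big(c_0+\sum_{\ell\in\mathcal C}c(\ell)\,e^{-2\pi wh_\ell(P)}\Big),\qquad w=\frac1{1-is(P)}.
\end{equation}
Since $\re w>0$, the sum converges absolutely by lemma \ref{lem:count}. It is visibly invariant under $G_0$, and the reflection $z\mapsto-z$ sends it to its complex conjugate.

\begin{prop}\label{prop:lift}
The function $\Psi$ is a singular series of excess $\eta$, for every $\eta>0$. It has period $N$ in $z$, and $\Psi=t^k(c_0^*+O(e^{-\pi t}))$ for $t\geq1$.
\end{prop}
\begin{proof}
We use the index-raising Hecke operators on Jacobi forms, as in \cite{EZ,Gritsenko}. Consider functions of $(\tau,\tau',\zeta)$, with $\tau$ in the upper half-plane, $\tau'\in\C$ and $\zeta\in\C^{2k}$. For a real matrix $g=\mat ABCD$ of determinant $m>0$, set
$$(f|g)(\tau,\tau',\zeta)=\frac{m^{k-1}}{(C\tau+D)^k}\,f\left(\frac{A\tau+B}{C\tau+D},\ m\tau'-\frac{mC\,\zeta\cdot\zeta}{C\tau+D},\ \frac{m\zeta}{C\tau+D}\right).$$
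This is a right action: on $SL_2(\R)$ it is the usual action on Jacobi forms, and the positive scalars act by dilations that commute with it. Let $S=\mat0{-1}10$, $T=\mat1101$, and
$$\theta=\sum_{\lambda\in L}\e(|\lambda|^2\tau+\tau'+2\lambda\cdot\zeta).$$
By Poisson summation, $\theta|S$ is $i^{-k}N^{-1}$ times the same sum taken over $L^*$. Thus $\theta$ is invariant under $-I$, $T$ and $ST^NS^{-1}$, which generate the congruence subgroup $\G_0(N)$. The cosets of $\G_0(N)$ in $SL_2(\Z)$ are represented among $I,S,ST$. Hence for each $\gamma\in SL_2(\Z)$ we have
\begin{equation}\label{eq:thetagamma}
\theta|\gamma=\sum_{\lambda\in L^*}\epsilon_\gamma(\lambda)\,\e(|\lambda|^2\tau+\tau'+2\lambda\cdot\zeta),\qquad|\epsilon_\gamma(\lambda)|\leq1.
\end{equation}

For $b\geq1$ let $\mathcal M_b$ be the set of matrices $\mat dj0{d'}$ with $dd'=b$, $d>0$ and $0\leq j<d'$. These represent the integer matrices of determinant $b$ modulo left multiplication by $SL_2(\Z)$. Those with $(d,N)=1$ represent, modulo $\G_0(N)$, the integer matrices of determinant $b$ with $N\mid C$ and $(A,N)=1$ \cite[prop 3.36]{Shimura}. The latter set is stable under right multiplication by $\G_0(N)$, so
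$$\theta_b=\sum_{g\in\mathcal M_b,\ (d,N)=1}\theta|g$$
is invariant under $\G_0(N)$. Carrying out the sum over $j$ gives
\begin{align*}
\theta_b&=\sum_{\substack{dd'=b\\(d,N)=1}}d^{k-1}\sum_{\substack{\lambda\in L\\ d'\mid|\lambda|^2}}\e\left(\frac{d|\lambda|^2}{d'}\tau+b\tau'+2d\lambda\cdot\zeta\right)\\
&=\sum_{a,\lambda:\ (a,b,\lambda)\in\mathcal C}c(a,b,\lambda)\,\e(a\tau+b\tau'+2\lambda\cdot\zeta).
\end{align*}

Now take $\zeta$ real, $\tau=z+it$ and $\tau'=-z+it$, so that $\tau\tau'=-z^2-t^2$ and $it/\tau=w$. The operator $|S$ turns the exponential indexed by $\ell=(a,b,\lambda)$ into
$$\tau^{-k}\,\e\left(-\frac{a-2\lambda\cdot\zeta+b|P|^2}{\tau}\right)=\tau^{-k}e^{-2\pi wh_\ell(P)}.$$
Comparing with \eqref{eq:Psi}, we obtain
\begin{equation}\label{eq:PsiS}
\Psi(P)=t^k\Big(E^*(\tau)+i^k\sum_{b\geq1}(\theta_b|S)(\tau,\tau',\zeta)\Big).
\end{equation}

We next expand $\theta_b|S$ in a Fourier series. For $g\in\mathcal M_b$ write $gS=\gamma g'$, with $\gamma\in SL_2(\Z)$ and $g'\in\mathcal M_b$. The map $g\mapsto g'$ is injective. If $g'=\mat dj0{d'}$, then by \eqref{eq:thetagamma} the series $\theta|\gamma g'$ involves only the exponentials $\e(a\tau+b\tau'+2\lambda\cdot\zeta)$ with $\lambda\in dL^*$ and $a=|\lambda|^2/b$. Its coefficients have modulus at most $d^{k-1}/d'$, and there are at most $d'$ values of $j$. Hence
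\begin{equation}\label{eq:A}
\theta_b|S=\sum_{\lambda\in L^*}A_b(\lambda)\,\e(a\tau+b\tau'+2\lambda\cdot\zeta),\qquad|A_b(\lambda)|\leq\sum_{d\mid b,\ \lambda\in dL^*}d^{k-1},
\end{equation}
where again $a=|\lambda|^2/b$. Moreover $\theta_b|S$ is invariant under $T^N$, so $A_b(\lambda)=0$ unless $Na\in\Z$.

At our chosen point, the exponential in \eqref{eq:A} equals
$$e^{-2\pi|\xi|t}\e(\xi\cdot x),\qquad\text{where}\quad\xi=(a-b,2\lambda),\quad|\xi|=a+b.$$
The terms of $E^*(\tau)$ have the same shape, with $b=0$ and $\lambda=0$. It remains to sum the moduli of the coefficients over $a+b\leq R$. The terms with $\lambda=0$ contribute $O(R^{k+1})$. For the others, recall that for any $\eta'>0$ the lattice $L^*$ has $O(r^{k-1+\eta'})$ vectors of square length $r>0$. (Fix all but two coordinates, and use the divisor bound for a binary quadratic form.) For given $a,b>0$, the total contribution is therefore
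$$O\Big(\sum_{d\mid b}d^{k-1}(ab/d^2)^{k-1+\eta'}\Big)=O\big((ab)^{k-1+\eta'}\big),$$
since $k\geq2$. There are $O(R^2)$ pairs $(a,b)$, so the sum is $O(R^{2k+2\eta'})$. This proves the first assertion. The other two follow because $a-b\in N^{-1}\Z$, and because each nonzero frequency has length at least $\frac12$.
\end{proof}

\begin{lem}\label{lem:collar}
There are constants $c>0$, $0<\varepsilon<\frac12$ and $t_1>0$ such that $\re\Psi\geq c$ whenever $|s|\leq2\varepsilon$ or $t\geq t_1/2$.
\end{lem}
\begin{proof}
The statement for large $t$ follows from proposition \ref{prop:lift}. For small $s$, group the terms of \eqref{eq:Psi} along rays:
$$\Psi=w^kc_0+\sum_{\ell\ \mathrm{primitive}}f(s,h_\ell),\qquad f(s,h)=w^k\big(E(iwh)-c_0\big).$$
We claim that for each $\delta>0$, we have $\re f(s,h)\geq-\delta e^{-h}$ for all $h>0$ once $|s|$ is small enough.

Assume $|s|\leq1$, so that $|w|\leq1$ and $\re w\geq\frac12$. Then $f(s,h)=O(e^{-\pi h})$ for $h\geq1$, which proves the claim for all large $h$. By \eqref{eq:Estar},
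$$w^kE(iwh)=h^{-k}E^*\left(\frac{s+i}{h}\right).$$
Since $c_0^*>0$, the real part of this tends to $+\infty$ as $h\to0$, uniformly in $s$. This proves the claim for all small $h$. On the remaining compact range of $h$, it follows by continuity from $f(0,h)>0$.

By lemma \ref{lem:count}, the sum of $e^{-h_\ell(P)}$ over primitive $\ell$ is bounded uniformly in $P$. Taking $\delta$ small, we conclude that $\re\Psi\geq c_0/2$ for all sufficiently small $|s|$.
\end{proof}

Fix a multiple $M$ of $2N$ such that
\begin{equation}\label{eq:M}
M\geq6,\qquad M\geq t_1^2+3,\qquad M>1+\frac{4(2+t_1)}{\varepsilon}.
\end{equation}
Let $\sigma$ now be the reflection $z\mapsto M-z$, and let $\G\leq\G_L$ be generated by $G_0$ and $\sigma$. By proposition \ref{prop:lift}, $\re\Psi$ is invariant under $\G$. The limit set of $G_0$ is $\Pi=\{z=0\}\cup\{\infty\}$, so the limit set $K_1$ of $\G$ is the closure of $\bigcup_{g\in\G}g\Pi$. Put
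$$X=\{x\in\R^n:0\leq z\leq1\}\cup\{\infty\}.$$

\begin{lem}\label{lem:pingpong}
For $g\in\G$, either $g\Pi=\Pi$, or $g\Pi\subset\gamma\sigma X$ for some $\gamma\in G_0$. Moreover $K_1\subset X\cup\sigma X$.
\end{lem}
\begin{proof}
Let $G_\infty\leq G_0$ be the stabilizer of $h_{(1,0,0)}=1/t$. Its elements fix $t$ and $z$, and act on $\zeta$ by Euclidean isometries. They therefore commute with $\sigma$ and preserve $\sigma X$. If $\gamma\in G_0\setminus G_\infty$, then $1/t(\gamma P)=h_\ell(P)$ for some $\ell\in\mathcal C$ with $b\geq1$. By \eqref{eq:hl}, for $z>0$ we have
$$0<z(\gamma P)=\frac{s(P)}{h_\ell(P)}\leq\frac1z.$$
Passing to the boundary gives $\gamma\sigma X\subset X$.

Any $g\in\G$ may be written as $\gamma_0\sigma\gamma_1\cdots\sigma\gamma_r$ with all $\gamma_i\in G_0$. If $r$ is minimal, then $\gamma_i\notin G_\infty$ for $0<i<r$. If $r=0$, then $g\Pi=\Pi$. Otherwise, starting from $\gamma_r\Pi=\Pi\subset X$ and working to the left, we find $g\Pi\subset\gamma_0\sigma X$. In both cases $g\Pi$ lies in the closed set $X\cup\sigma X$.
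\end{proof}

\begin{prop}\label{prop:hull}
Each point of $\hull(K_1)$ is $\G$-equivalent to a point with $0\leq s\leq\varepsilon$, or to a point with $t\geq t_1$.
\end{prop}
\begin{proof}
By lemma \ref{lem:pingpong}, the hull lies in the slab $0\leq z\leq M$. Suppose that it contains an orbit on which $s>\varepsilon$ and $t<t_1$ throughout. For each $\zeta$, the open ball of radius $\frac M2-1$ about $(\frac M2,\zeta)$ misses $K_1$. Using \eqref{eq:M}, we see that every point of the orbit satisfies
$$\left(z-\tfrac M2\right)^2>\left(\tfrac M2-1\right)^2-t_1^2\geq\left(\tfrac M2-2\right)^2,$$
so that $z<2$ or $z>M-2$.

Choose $P$ in the orbit such that $s(P)$ is less than twice the infimum of $s$ over the orbit. If $z(\gamma P)>M-2$ for some $\gamma\in G_0$, then
$$s(\sigma\gamma P)<\frac{2}{M-2}\,s(P)\leq\frac{s(P)}{2},$$
which is impossible. Hence $z(\gamma P)<2$. Writing $\rho=\sqrt{z^2+t^2}$, we conclude that
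\begin{equation}\label{eq:rho}
\rho(\gamma P)<2+t_1\qquad\text{for all }\gamma\in G_0.
\end{equation}

The perpendicular from $P$ to the hyperplane $z=0$ is a circular arc, along which $\zeta$ and $\rho$ are constant. Let $P'=(z',\zeta,t')$ be the point of this arc with $s(P')=\varepsilon$, so that $z'\geq\rho\varepsilon/2$. The hyperplane through $P'$ orthogonal to the arc cuts off an open half-space containing $P$. Its boundary at infinity is the open ball $B(P)$ with center $(\rho^2/z',\zeta)$ and radius $\rho t'/z'$. On this ball,
\begin{equation}\label{eq:ball}
0<z<\frac{2\rho(P)^2}{z'}\leq\frac{4\rho(P)}{\varepsilon}.
\end{equation}
The construction is equivariant, that is, $\gamma B(P)=B(\gamma P)$ for $\gamma\in G_0$.

Since $P\in\hull(K_1)$, the open ball $B(P)$ meets $K_1$, and hence meets some $g\Pi$. It misses $\Pi$, so by lemma \ref{lem:pingpong} it meets $\gamma\sigma X$ for some $\gamma\in G_0$. Then $B(\gamma^{-1}P)$ contains a point with $z\geq M-1$. By \eqref{eq:rho} and \eqref{eq:ball}, this contradicts the last inequality in \eqref{eq:M}.
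\end{proof}

We now finish the proof of theorem \ref{thm:high}. Both $\arsinh s$ and $\log t$ are $1$-Lipschitz. Lemma \ref{lem:collar} and proposition \ref{prop:hull} therefore show that $\re\Psi\geq c$ within some fixed positive distance of $\hull(K_1)$.

Proposition \ref{prop:hull} also shows that the hull is covered by the $\G$-translates of the two regions
$$\{0\leq s\leq\varepsilon\}\qquad\text{and}\qquad\{0\leq z\leq M,\ t\geq t_1\}.$$
The unit neighborhood of the first has finite volume modulo $G_0$, and that of the second has finite volume modulo $L$. So the unit neighborhood of the convex core of $\G$ has finite volume. The finite subgroups of $\G$ have bounded order, since $\G$ embeds in $GL_{n+2}(\Z)$. These two properties together are one of the equivalent definitions of geometric finiteness in \cite{Bowditch}.

Finally, let $\iota'$ be inversion in the unit sphere about the point $(\frac M2,0)$, which does not lie in $K_1$. This is the conjugate of $\iota\in G_0$ by a translation through a multiple of $N$, so it preserves $\Psi$. The limit set of $\iota'\G\iota'$ is the compact set $K=\iota'K_1\subset\R^n$, and $\re\Psi\geq c$ within a fixed positive distance of $\hull(K)$. Lemma \ref{lem:criterion} and proposition \ref{prop:lift} give $\dim_FK\leq n-1+2\eta$ for every $\eta>0$. On the other hand, $K$ contains the two distinct round spheres $\iota'\Pi$ and $\iota'\sigma\Pi$. Hence $\dim_FK=n-1$, and $K$ lies in no sphere or hyperplane. Lemma \ref{lem:gap} gives $\dim_HK>n-1$, and theorem \ref{thm:high} is proved.\qed

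\end{document}
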